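\documentclass[oneside,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\tb}{\mathtt{tb}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\title[Smoothing $C^0$-contact three-manifolds]{$C^0$-limits of contactomorphisms and the smoothing of contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homeomorphism between contact three-manifolds is a uniform limit of contactomorphisms if and only if it preserves the orientation and, locally, takes solid tori that have a standard Legendrian unknot as a core to solid tori of the same kind. In particular, being such a limit is a local property. We also prove contact versions of the theorems of Moise and Cerf--Hatcher. Every $C^0$-contact three-manifold carries a compatible smooth contact structure, unique up to contactomorphism, and the contactomorphism group of a closed contact three-manifold is weakly homotopy equivalent to its $C^0$-closure.
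\end{abstract}

\maketitle

\section{Introduction and results}

A homeomorphism $h \colon (M,\xi) \to (M',\xi')$ between contact 3-manifolds is {\bf locally contact} if every point has a neighborhood $U$ on which $h$ is a uniform limit of smooth contact embeddings $U \to M'$. The approximating sequences on different neighborhoods need not be related in any way. Our manifolds are Hausdorff, second countable and without boundary, and they are oriented by their contact structures. We assume neither compactness nor co-orientability. Distances $d$ come from auxiliary Riemannian metrics, $B_r(K)$ is the open $r$-neighborhood of $K$, and a map is {\bf $\epsilon$-small} if it moves every point by less than $\epsilon$. A {\bf Darboux chart} is an open subset that is contactomorphic to $(\R^3,\xi_{st}=\ker(dz-y\,dx))$.

A locally contact diffeomorphism is a contactomorphism; see Eliashberg \cite{El87}, M\"uller--Spaeth \cite{MS} and M\"uller \cite{Mu}. Dimitroglou Rizell and Sullivan \cite{DRS1} proved that if a $C^0$-limit of contactomorphisms is a homeomorphism and takes a Legendrian knot to a smooth knot, then the image is a Legendrian knot contactomorphic to the original one. Their source of rigidity is Bennequin's inequality $\tb \le -1$ for Legendrian unknots in $\R^3$ \cite{Be}. Our first result is a converse. It says that the obstruction coming from this inequality is the only obstruction to approximating a homeomorphism by contactomorphisms.

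\begin{defn}
An {\bf open solid torus} is an open subset $N$ homeomorphic to $S^1 \times \R^2$. A {\bf core} of $N$ is the image of $S^1\times\{0\}$ under some such homeomorphism. An open solid torus in a Darboux chart $U$ is {\bf thick} if one of its cores is a Legendrian unknot in $U$ with $\tb=-1$.
\end{defn}

\begin{mainthm}
\label{thm:approx}
For a homeomorphism $h\colon (M,\xi) \to (M',\xi')$ between contact 3-manifolds, the following are equivalent.
\begin{enumerate}
\item For every continuous function $\epsilon \colon M \to (0,\infty)$ there is a contactomorphism $\varphi \colon M \to M'$ with $d(\varphi(x),h(x))<\epsilon(x)$ for all $x$.
\item The map $h$ is locally contact.
\item The map $h$ preserves the orientation, and $M$ is covered by Darboux charts $U$ with the following property: $h(U)$ lies in a Darboux chart $U'$, and $h$ takes every thick solid torus in $U$ to a thick solid torus in $U'$.
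\end{enumerate}
\end{mainthm}

Thus two contact 3-manifolds that are related by a locally contact homeomorphism are contactomorphic. Tightness, fillability, Giroux torsion and all Floer-theoretic invariants are therefore preserved by such maps.

Locally contact homeomorphisms form a pseudogroup. In analogy with the symplectic case (cf.~\cite{HLS}), a {\bf $C^0$-contact 3-manifold} is a topological manifold with an atlas modelled on $(\R^3,\xi_{st})$ whose transition maps are locally contact. A {\bf smoothing} of it is a smooth structure together with a smooth contact structure for which the charts of the atlas are locally contact. The next result is the contact counterpart of the theorem of Moise \cite{Mo} and Munkres \cite{Mun}.

\begin{mainthm}
\label{thm:smoothing}
Every $C^0$-contact 3-manifold has a smoothing. Any two smoothings are related by a contactomorphism that is arbitrarily $C^0$-close to the identity.
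\end{mainthm}

By the work of Cerf \cite{Ce} and Hatcher \cite{Hat}, the diffeomorphism group of a closed 3-manifold has the weak homotopy type of its homeomorphism group. This also has a contact counterpart. Give $\Cont(M,\xi)$ the $C^\infty$-topology, and let $\overline{\Cont}(M,\xi)$ be its closure in the homeomorphism group, with the $C^0$-topology.

\begin{mainthm}
\label{thm:homotopy}
Let $(M,\xi)$ be a closed contact 3-manifold.
\begin{enumerate}
\item For all $k \ge 0$ and $\epsilon>0$ there is $\delta>0$ such that every continuous map $S^k \to \Cont(M,\xi)$ with $\delta$-small values extends to a continuous map $D^{k+1} \to \Cont(M,\xi)$ with $\epsilon$-small values.
\item The inclusion $\Cont(M,\xi) \to \overline{\Cont}(M,\xi)$ is a weak homotopy equivalence.
\end{enumerate}
\end{mainthm}

For $k=0$ this says that a $C^0$-small contactomorphism is the endpoint of a $C^0$-small smooth contact isotopy. Hence each contact isotopy class is both open and closed in $\Cont(M,\xi)$ for the $C^0$-topology.

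We give two applications to homeomorphisms that come with no approximations at all. An embedding $\iota \colon T^2 \to M$ is {\bf pre-Lagrangian} if it pulls back some contact form to a closed form. Its {\bf slope} is the line in $H^1(T^2;\R)$ spanned by this form.

\begin{maincor}
\label{cor:shape}
Let $h \colon M \to M'$ be a homeomorphism between contact 3-manifolds. Assume that for every pre-Lagrangian embedding $\iota \colon T^2 \to M$ and every neighborhood $V$ of $h(\iota(T^2))$, the map $h \circ \iota$ is homotopic in $V$ to a pre-Lagrangian embedding with the same slope as $\iota$. Then $h$ is a uniform limit of contactomorphisms.
\end{maincor}

The hypothesis holds when $h$ preserves the modified contact shape in the sense of M\"uller. So in dimension three the corollary answers, for this invariant, the question in \cite[Section 10]{Mu} of whether shape-preserving homeomorphisms are limits of contactomorphisms.

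Massot has proposed the homeomorphisms that are bi-Lipschitz for Carnot--Carath\'eodory metrics as another notion of contact homeomorphism; see the discussion in \cite{Us}. Our second application treats those of small distortion. We do not know whether the bound on the distortion is needed.

\begin{maincor}
\label{cor:lipschitz}
There is a universal constant $\kappa>1$ such that every homeomorphism between contact 3-manifolds that is $\kappa$-bi-Lipschitz for some Carnot--Carath\'eodory metrics is a uniform limit of contactomorphisms.
\end{maincor}

Most earlier work starts from a sequence of contactomorphisms and asks what its limit preserves. Legendrians are treated in \cite{DRS1,St,DRS2}, coisotropic submanifolds by Usher \cite{Us} and Asano--Ike--Kuo--Li \cite{AIKL}, and characteristic foliations of surfaces by Serraille--Stoki\'c \cite{SSk}. The $C^0$-topology of the contactomorphism group is studied by Serraille--Stojisavljevi\'c \cite{SSj}. The result closest to Theorem \ref{thm:approx} is M\"uller's theorem that a \emph{smooth} shape-preserving embedding is contact \cite{Mu}. The authors of \cite{AIKL} record as unknown whether a $C^0$-small contactomorphism can be cut off, or joined to the identity, while remaining $C^0$-small. In dimension three, see Proposition \ref{prop:cutoff} and Theorem \ref{thm:homotopy}. We make no claims in higher dimensions.

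All the results rest on Proposition \ref{prop:main}, which recognizes $\xi_{st}$ up to a diffeomorphism of bounded displacement from a periodic family of thick solid tori. Comparing contact structures by cutting into tight balls is a method of Giroux \cite{Gi00,Gi02}, Honda \cite{Ho} and Torisu \cite{To}; see also Colin--Giroux--Honda \cite{CGH}. Obtaining control by lifting from a compact quotient and rescaling is an idea from Kirby's torus trick \cite{Ki}. The main new step shows that thick solid tori, each tested on its own, determine the dividing set on the boundary of a whole handlebody.

\section{Some prerequisites on cores and convex surfaces}

\subsection{Homeomorphisms and cores}

We use two classical theorems.

\begin{enumerate}[label=(T\arabic*)]
\item \label{T1} Let $h$ be a homeomorphism between smooth 3-manifolds that is a diffeomorphism near a closed, possibly empty, subset $C$. Then $h$ can be uniformly approximated by diffeomorphisms that agree with it near $C$ \cite{Mo,Mun,Ham}.
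\item \label{T2} Let $K \subset U \subset M$ with $K$ compact and $U$ open, and let $C'$ be a neighborhood of a closed, possibly empty, subset $C \subset M$. Let $f \colon U \to M$ be a topological embedding that is the identity on $U\cap C'$. If $f$ is sufficiently close to the inclusion, then it agrees near $K$ with a homeomorphism of $M$ which is the identity near $C$ and is as close to the identity as we wish. Its support lies in a compact subset of $U$ that does not depend on $f$ \cite[Theorem 5.1]{EK}.
\end{enumerate}

If a smooth knot is a core of a smooth solid torus, then the fundamental group of its complement in the solid torus is $\Z^2$. It is therefore smoothly isotopic to the central circle; see \cite{Ne} and the proof of \cite[Lemma 5.2]{DRS1}. The following lemma is a variant of the latter result.

\begin{lem}
\label{lem:core}
Let $\Lambda$ be a core of an open solid torus $N$, and let $h$ be an embedding of $N$ into a 3-manifold. If an embedding $g$ of $N$ is sufficiently close to $h$ in the compact-open topology, then $g(\Lambda)$ is a core of $h(N)$, and $h(\Lambda)$ is a core of $g(N)$.
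\end{lem}
\begin{proof}
Fix a compact neighborhood $K \subset N$ of $\Lambda$. By \ref{T2} there is a homeomorphism $k$ of $N$ that equals $h^{-1}g$ on $K$ and is so small that $k^{-1}(\Lambda) \subset K$. Then $g(\Lambda)=h(k(\Lambda))$ and $h(\Lambda)=g(k^{-1}(\Lambda))$.
\end{proof}

\subsection{Collared convex surfaces}
\label{sec:convex}

Consider the space of co-oriented contact elements of the plane,
$$\left(S^1_\theta \times \R^2_{(r,t)},\ \ker(\cos\theta\,dr+\sin\theta\,dt)\right).$$
Suppose that the contact planes along a framed Legendrian knot have twisting $-1$ relative to the framing. Then a neighborhood of the knot can be identified with a neighborhood of $S^1\times\{0\}$ in this model, so that the framing becomes $\partial_r$. We call such coordinates {\bf collar coordinates}.

A compact connected orientable surface with non-empty boundary is {\bf collared} if each boundary component comes with collar coordinates in which the surface is the product of $S^1$ and a ray from the origin. We call a collared surface {\bf convex} if it has a transverse contact vector field that, near each boundary component, is a constant unit normal of the ray. The dividing set is the locus where this vector field lies in the contact planes. It has two endpoints on each boundary component.

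Suppose that two such surfaces meet at a right angle along a boundary component, in common collar coordinates. We can then round the corner of the curve in the $(r,t)$-plane. Vector fields on the plane lift to contact vector fields, so the rounded union is convex. Its dividing set consists of the two original ones, joined by two arcs. The rounding can be done arbitrarily close to the corner.

Besides the Legendrian realization principle \cite[Theorem 3.7]{Ho}, we need the following facts.

\begin{enumerate}[label=(C\arabic*)]
\item \label{C1} A collared surface becomes convex after a $C^\infty$-small isotopy supported away from its boundary \cite[Proposition 3.1]{Ho}.
\item \label{C2} In a tight manifold, the dividing set of a convex sphere is connected, and that of a convex disc has no closed component (Giroux's criterion; see \cite[Theorem 3.5]{Ho}).
\item \label{C3} Let $V$ be a tight solid torus with convex boundary whose dividing set consists of two longitudes. Then the largest contact framing of a Legendrian core of $V$ is the framing given by these longitudes. Indeed, up to Giroux flexibility $V$ is a standard neighborhood of the zero-section in $J^1S^1$ \cite[Proposition 4.3]{Ho}, where the bound is Bennequin's inequality in the form \cite[Lemma 3.3]{DRS1}.
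\item \label{C4} A tight open 3-ball is contactomorphic to $(\R^3,\xi_{st})$. Two tight contact structures on an open 3-ball that agree outside a compact set differ by a compactly supported diffeomorphism \cite{El92,El93}.
\end{enumerate}

The next lemma is Giroux's flexibility theorem \cite{Gi91}. We include the proof because we need to control the support.

\begin{lem}
\label{lem:match}
Let $\xi$ and $\xi'$ be co-orientable contact structures that induce the same orientation and agree near the boundary of a collared surface $S$. Assume that $S$ is convex for both, and that the two dividing sets are isotopic relative to a neighborhood of $\partial S$. Then there is a compact set $S_0 \subset S\setminus\partial S$ such that every neighborhood of $S_0$ supports a diffeomorphism $\phi$ with $\phi^*\xi'=\xi$ near $S$.
\end{lem}
\begin{proof}
Choose the two contact vector fields to point to the same side of $S$. Let $S_0$ be the complement of a thin open collar of $\partial S$. Near the closure of this collar the contact structures agree, the vector fields agree, and the isotopy is stationary. By isotopy extension and uniqueness of tubular neighborhoods, we may pull back $\xi'$ by a diffeomorphism supported near $S_0$ so that the dividing sets coincide, and both vector fields equal $\partial_t$ on a thin neighborhood $S\times(-a,a)$.

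There we have $\xi=\ker(\beta+u\,dt)$ and $\xi'=\ker(\beta'+u'dt)$, with $\beta,\beta',u,u'$ independent of $t$. The functions $u$ and $u'$ vanish transversely on the same set. After rescaling the second form we may therefore assume $u'=u$, and then $\beta'=\beta$ outside $S_0$. The contact condition $u\,d\beta+\beta\wedge du>0$ is linear in $\beta$. Hence the forms $\beta+s(\beta'-\beta)+u\,dt$, for $s\in[0,1]$, are contact forms on $S\times\R$. The vector field in Gray's theorem is independent of $t$ and vanishes outside $S_0\times\R$. It thus generates an isotopy $\psi_s$ of $S\times\R$ with $\psi_1^*\xi'=\xi$.

Let $\chi(t)$ be a cut-off function that equals $1$ near $0$ and is positive exactly on $(-a,a)$. The $\xi'$-contact vector field with Hamiltonian $\chi u$ is the sum of $\chi\,\partial_t$ and a vector field tangent to the characteristic foliations of the surfaces $S\times\{t\}$. On the collar these foliations are tangent to the circles parallel to $\partial S$. Flowing $S\times\{0\}$ along this vector field gives a $\xi'$-contact embedding $j\colon S\times\R\to S\times(-a,a)$. It is the identity near $S\times\{0\}$ and takes $S_0\times\R$ into $S_0\times(-a,a)$.

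Near $S\times\{0\}$, the embeddings $j\circ\psi_s$ form an isotopy of the inclusion that is stationary outside $S_0\times\R$. Extend it to an ambient isotopy supported near $S_0\times[-a,a]$, and let $\phi$ be the time-one map.
\end{proof}

\section{Recognizing the standard contact structure}
\label{sec:main}

In this section $\xi=\xi_{st}$. We measure distances in $\R^3$ with the Carnot--Carath\'eodory metric $d_c$, for which the length of a Legendrian path is that of its projection to the $(x,y)$-plane. It induces the usual topology. The Heisenberg translations
$$(x,y,z)\mapsto(x+a,\ y+b,\ z+bx+c)$$
are isometric contactomorphisms. Those with $a,b,c\in\Z$ form a group $G$, and $Y=\R^3/G$ is a closed contact manifold.

\begin{prop}
\label{prop:main}
There are a constant $L$ and a family $\mathcal T$ of bounded thick solid tori in $\R^3$, consisting of finitely many $G$-orbits, with the following property. Let $U\subset\R^3$ be open. Let $g\colon U\to\R^3$ be an orientation-preserving smooth embedding such that $g(T)$ is thick for every $T\in\mathcal T$ with $\overline T\subset U$. Then there is a diffeomorphism $\phi$ of $U$ such that:
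\begin{enumerate}[label=(\roman*)]
\item $\phi$ is $L$-small;
\item $g\circ\phi$ is contact at all points at distance more than $L$ from $\R^3\setminus U$; and
\item $\phi$ is the identity outside the $L$-neighborhood of the set $\{g^*\xi\ne\xi\}$.
\end{enumerate}
\end{prop}

The dilation $(x,y,z)\mapsto(sx,sy,s^2z)$ is a contactomorphism that multiplies $d_c$ by $s$. So for every $s>0$ the proposition also holds for the dilated family $\mathcal T_s$ and the constant $sL$.

\subsection{A Legendrian graph with many unknots}

By Giroux \cite{Gi02}, the contact manifold $Y$ is supported by an open book. After positive stabilizations, its page $R$ has positive genus and connected boundary. Choose a trivalent spine $\Gamma\subset R$. No edge is a loop, because a loop at a trivalent vertex would be parallel to an entire boundary component of $R$.

Build $R$ from discs at the vertices and Weinstein one-handles along the edges. This gives a Liouville form $\lambda$ that vanishes on the tangent vectors of $\Gamma$. Near each vertex we have $\lambda=\frac12\rho^2d\vartheta$ in polar coordinates, and the edges are three rays at angles of $120^\circ$. We use $\lambda$ in the Thurston--Winkelnkemper construction, and recall that the supported contact structure is unique up to isotopy; see \cite{Gi02,Et}. We may thus assume that near $\Gamma$ the contact structure is $\ker(dz+\lambda)$ on $R\times\R$, with $R\times\{0\}$ contained in a page. In particular, $\Gamma$ is Legendrian.

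Let $e$ be an edge. Choose coordinates $(x,y)$ on a neighborhood of $e$ in $R$ with $e=[0,l]\times\{0\}$ and $d\lambda=dx\wedge dy$, which near the two vertices are Euclidean for the polar coordinates above. After adding a function of $(x,y)$ to $z$, the contact form is $dz-y\,dx$ and $e$ is a segment of the $x$-axis. Take a $C^1$-small function $u\colon[0,l]\to[0,\infty)$ with a single interior critical point, which is non-degenerate. We require $u=\frac m2x^2$ near $0$ and $u=\frac m2(l-x)^2$ near $l$, where $m=\tan80^\circ$. The Legendrian arcs
$$e^\pm=\{(x,\pm u'(x),\pm u(x));\ x\in[0,l]\}$$
have the same endpoints as $e$. They leave these points along rays that make angles of $80^\circ$ with $e$.

Add the arcs $e^\pm$ for all edges $e$, and perturb them slightly away from the vertices. We obtain an embedded Legendrian graph $\Gamma^+\supset\Gamma$. At each vertex there are nine rays, $40^\circ$ apart. We group them into three {\bf triples}, each consisting of an edge of $\Gamma$ and its two neighboring rays. By the choice of angles:
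\begin{equation}
\label{eq:triples}
\text{the arcs $e$, $e^+$, $e^-$ leave each endpoint of $e$ in three different triples.}
\end{equation}

A {\bf test cycle} is a union of two of the three arcs $e,e^+,e^-$. Its projection to the $(x,y)$-plane is a figure eight with two corners. Round the corners while keeping the signed area equal to zero, and lift. The result is a nearby Legendrian knot whose Lagrangian projection has one crossing. It is an unknot with $\tb=-1$, and we call it the {\bf rounding} of the cycle.

\subsection{A periodic decomposition}

Let $R^+$ be a ribbon of $\Gamma^+$, and let $H$ be a standard neighborhood of $\Gamma^+$; see \cite{Gi02} and \cite[Section 4]{Et}. Thus $H$ is $R^+\times[-1,1]$ with rounded edges, and $\partial H$ is convex with dividing set $\partial R^+\times\{0\}$. We cut $R^+$ along the following disjoint properly embedded arcs:
\begin{itemize}
\item for each triple, a {\bf main arc} near the vertex that crosses exactly the three rays of the triple;
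\item for each triple, a second arc, further from the vertex, that crosses two adjacent rays of the triple;
\item for each edge of $\Gamma^+$, two arcs that cross only this edge.
\end{itemize}
These arcs cut $R^+$ into discs, each of which is adjacent to two or three arcs.

Each arc $a$ gives a disc $D_a=a\times[-1,1]$, whose boundary $\mu_a$ meets the dividing set twice. By Legendrian realization, an isotopy supported away from $\Gamma^+$ makes all the curves $\mu_a$ Legendrian with twisting $-1$. So they are unknots with $\tb=-1$. After an isotopy near these curves, they have collar coordinates in which
$$H=\{r\le0\}\qquad\text{and}\qquad D_a=\{r\le0,\ t=0\}.$$

The discs $D_a$ cut $H$ into balls, which we call {\bf blocks}. The intersection of a block with $\partial H$ is its {\bf side}. It is a collared annulus or a collared pair of pants. By \ref{C1} we may assume that all sides and all discs $D_a$ are convex.

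A block is {\bf central} if it contains a vertex. The non-central blocks met by an edge $e$ of $\Gamma$ form a chain. Their union is a ball, the {\bf tube} of $e$, which joins two central blocks along the discs of two main arcs. Let $H_\Gamma$ be the union of the central blocks and the tubes. It is a neighborhood of $\Gamma$.

For a test cycle $c$, let $H_c$ be the union of the blocks that it meets. By \eqref{eq:triples}, the cycle passes through each of these blocks once. Two of them share a disc $D_a$ only if $c$ crosses $a$. Hence $H_c$ is a solid torus with corners, and the rounding of $c$ is a core of it.

Next choose a standard neighborhood $N\subset\Int H_\Gamma$ of $\Gamma$. The ribbon of $\Gamma$ is isotopic to the page. Therefore $Y\setminus\Int N$ is again a product $R\times[-1,1]$, with the dividing set of $\partial N$ corresponding to $\partial R\times\{0\}$. A system of arcs that cuts $R$ into a disc gives disjoint discs $F_j\subset Y\setminus\Int N$. Their boundaries meet the dividing set twice, and the complement of $N\cup\bigcup_jF_j$ is an open ball. As before, we arrange that the discs $F_j$ are collared and convex, keeping $N\subset\Int H_\Gamma$.

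We now lift everything to $\R^3$ and keep the notation. The family $\mathcal T$ consists of the following open solid tori, chosen $G$-invariantly:
\begin{itemize}
\item for each test cycle $c$, a thin tubular neighborhood $T_c\subset\Int H_c$ of its rounding;
\item for each arc $a$, a thin tubular neighborhood $T_a$ of $\mu_a$.
\end{itemize}
They are all thick. We take the $T_a$ to be disjoint from each other and from all the $T_c$.

By a {\bf piece} we mean a block, a side, a tube, a disc $D_a$ or $F_j$, a member of $\mathcal T$, or a component of $\R^3\setminus(N\cup\bigcup_jF_j)$. For each edge $e$, we also count as a piece the union of its three solid tori $H_c$ and of spanning discs for their cores. Each piece is bounded, and there are finitely many up to the action of $G$. Fix a number $L_0$ larger than all their diameters.

\subsection{Proof of Proposition \ref{prop:main}}

Put $\xi'=g^*\xi$. This contact structure is tight and co-orientable, and it induces the same orientation as $\xi$. We keep the decomposition fixed and change $g$, and with it $\xi'$, in eight rounds. In each round we precompose $g$ with diffeomorphisms that have pairwise disjoint supports, each lying in a small neighborhood of a single piece.

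We first describe the rounds for $U=\R^3$. General $U$ and the properties (i)--(iii) are treated at the end. Note that $g$ preserves the orientation and takes spanning discs to spanning discs. It therefore preserves the integers that measure framings of the unknotted solid tori $T_a$ and $H_c$.

\medskip
\emph{Step 1: The curves $\mu_a$.} Since $g(T_a)$ is thick, $T_a$ has a $\xi'$-Legendrian core $\mu_a'$ with $\tb=-1$. A compactly supported isotopy of $T_a$ moves $\mu_a$ to $\mu_a'$. It matches the contact framings, because both knots have $\tb=-1$. By the Legendrian neighborhood theorem we can choose it so that its final map pulls $\xi'$ back to $\xi$ near $\mu_a$. After this round, $\xi'=\xi$ near every $\mu_a$. Nothing has changed on the solid tori $T_c$.

\medskip
\emph{Step 2: Convexity.} The sides and the discs $D_a$ are now collared for $\xi'$. By \ref{C1} we make them convex for $\xi'$, using $C^\infty$-small diffeomorphisms supported away from the curves $\mu_a$. Before this round, each $H_c$ had a $\xi'$-Legendrian core with $\tb=-1$, since $g(T_c)$ is thick. This is still true afterwards if the diffeomorphisms are small enough.

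\medskip
\emph{Step 3: Comparing the dividing sets.} This step does not change $g$. All corners are rounded inside the region where $\xi'=\xi$.

For either contact structure, the rounded boundary of a block is a convex sphere, so its dividing set is connected by \ref{C2}. Hence each $D_a$ carries a single dividing arc, and a side carries no closed dividing curve. Nor does a side carry an arc with both ends on the same $\mu_a$. Such an arc would close up with the arc on $D_a$ to form a component that misses the other discs of the block. Since each $\mu_a$ contains two endpoints, we conclude:
\begin{itemize}
\item on an annular side, the dividing set consists of two arcs from one boundary component to the other;
\item on a pair of pants, it consists of three arcs, one joining each two boundary components.
\end{itemize}

Such arc systems are unique up to isotopies that may move the boundary. So, relative to a neighborhood of the boundary, the dividing set of $\xi'$ on a side is obtained from that of $\xi$ by applying an integer number of right-handed half twists along each boundary component. Fix such integers. Let $n_a$ be the sum of the two integers belonging to $\mu_a$, one from each adjacent side. For $\gamma\in\{e,e^+,e^-\}$, let $n(\gamma)$ be the sum of $n_a$ over the arcs $a$ that $\gamma$ crosses. We claim that
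\begin{equation}
\label{eq:twist}
n(e)=0\quad\text{for every edge $e$ of $\Gamma$.}
\end{equation}

Let $c=\gamma\cup\gamma'$ be a test cycle. The rounded torus $\partial H_c$ is convex for both structures. It consists of the sides of the blocks in $H_c$, together with those discs $D_a$ of these blocks for which $c$ does not cross $a$. The curves $\mu_a$ for which $c$ does cross $a$ are meridians. They cut $\partial H_c$ into annuli, and each annulus carries two dividing arcs from one boundary component to the other. Since the dividing set separates the torus, it consists of two longitudes.

For both structures, $H_c$ has a Legendrian core with $\tb=-1$. It has no Legendrian core with larger $\tb$, by Bennequin's inequality applied to the unknotted solid tori $H_c$ and $g(H_c)$ in $(\R^3,\xi_{st})$. By \ref{C3}, the dividing curves of both structures have framing $-1$.

On the other hand, the two dividing sets on $\partial H_c$ differ by our half twists. A half twist along a curve $\mu_a$ with $D_a\subset\partial H_c$ does not affect the isotopy class, since it takes place in a disc that carries a single dividing arc. The remaining half twists are along meridians, and by \eqref{eq:triples} their total number is $n(\gamma)+n(\gamma')$. They change the framing by $\pm\frac12(n(\gamma)+n(\gamma'))$. Applying this to the three test cycles of $e$ gives
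$$n(e)+n(e^+)=n(e)+n(e^-)=n(e^+)+n(e^-)=0,$$
and \eqref{eq:twist} follows.

\medskip
\emph{Step 4: Removing the half twists.} From now on we only use $H_\Gamma$. The tube of $e$ is bounded by the discs of two main arcs and by an annulus $A_e$, which is made of sides and of the other discs. After rounding its corners away from $N$, the annulus $A_e$ is collared and convex for both structures. Let $p$ and $p'$ be the numbers of half twists along the two components of $\partial A_e$ on the adjacent central sides. By \eqref{eq:twist}, the two dividing sets on $A_e$ differ by $-p-p'$ half twists.

In the collar coordinates at a component of $\partial A_e$, consider the diffeomorphism
$$(\theta,r,t)\mapsto(\theta+\pi\chi(r,t),\ r,\ t),$$
where $\chi$ has very small support and equals $1$ near the origin. It preserves the central side, the disc and the annulus that meet there. Near $S^1\times\{0\}$ it preserves the contact planes and the vector fields $\partial_r$ and $\partial_t$. So after pulling back $\xi'$ by this map, the three surfaces are still convex, and $\xi'=\xi$ still holds near their common boundary. The dividing sets on the central side and on $A_e$ change by opposite half twists.

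Apply the powers of these maps that cancel $p$ and $p'$. This also cancels the twisting on $A_e$. After this round, the dividing sets of $\xi$ and $\xi'$ are isotopic, relative to a neighborhood of the boundary, on every central side, on every annulus $A_e$, and on the disc of every main arc.

\medskip
\emph{Step 5: The handlebody.} Apply Lemma \ref{lem:match} to each of these surfaces, choosing the support to be disjoint from all the other surfaces. Then $\xi'=\xi$ near the boundary of every central block and every rounded tube. In one more round, apply \ref{C4} to their interiors. Now $\xi'=\xi$ on a neighborhood of $N$.

\medskip
\emph{Step 6: The exterior.} The discs $F_j$ are now collared for $\xi'$. We make them convex for $\xi'$ by \ref{C1}. By \ref{C2} both dividing sets on $F_j$ are single arcs, so Lemma \ref{lem:match} applies. The supports in these two rounds can be taken disjoint from $N$. Thus $\xi'=\xi$ near $N\cup\bigcup_jF_j$. A last round, in which \ref{C4} is applied to the complementary open balls, gives $\xi'=\xi$ everywhere.

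\medskip
\emph{The properties (i)--(iii).} Let $\phi$ be the composition of the eight rounds, and put $L=50L_0$. Each round is $L_0$-small, which gives (i).

The operation on a piece depends only on the solid tori, spanning discs and earlier operations that belong to pieces within distance $2L_0$ of it. For general $U$ we can therefore perform, in the $k$th round, exactly those operations whose piece is at distance more than $5kL_0$ from $\R^3\setminus U$. This gives (ii).

Finally, we omit an operation whenever $\xi'$ already equals $\xi$ near the curve, surface or ball concerned, and on such a surface we use the same contact vector field for both structures. In particular, nothing is done in Step 4 at a central side near which $\xi'=\xi$. Each round is then supported within distance $2L_0$ of the set where the two structures differ at the start of that round. This gives (iii). \qed

\section{Approximation by contactomorphisms (Proof of Theorem \ref{thm:approx})}

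\subsection{Cutting off small contact embeddings}

For an embedding $f\colon U\to M$ of an open subset $U\subset M$, let $\supp f$ be the closure in $U$ of $\{x;\ f(x)\neq x\}$.

\begin{prop}
\label{prop:cutoff}
Let $(M,\xi)$ be a contact 3-manifold, let $K\subset U\subset M$ with $K$ compact and $U$ open, and let $\epsilon>0$. There is $\delta>0$ such that every $\delta$-small contact embedding $f\colon U\to M$ agrees near $K$ with an $\epsilon$-small contactomorphism $\bar f$ of $M$ whose support is a compact subset of $U\cap B_\epsilon(\supp f)$.
\end{prop}
\begin{proof}
Assume first that $K$ lies in a Darboux chart. Shrink $U$ so that it is relatively compact in the chart. Since $d$ and $d_c$ are uniformly equivalent on compact sets, we may take $M=\R^3$ and $d=d_c$.

Fix a compact neighborhood $K'\subset U$ of $K$, and cover $U$ by finitely many closed sets of diameter less than $\epsilon/6$. Given $f$, let $C$ be the union of those sets whose distance from $\supp f$ exceeds $\epsilon/6$. There are only finitely many possibilities for $C$. Hence \ref{T2} and \ref{T1} give a compact set $K''\subset U$, independent of $f$, with the following property. If $\delta$ is small enough, there is a diffeomorphism $g$ of $\R^3$, as small as we wish, that equals $f$ near $K'$ and is supported in $K''\cap B_{\epsilon/2}(\supp f)$.

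Choose $s$ so that $sL$ is less than $\epsilon/3$, less than the distance from $K$ to $\R^3\setminus K'$, and less than the distance from $K''$ to $\R^3\setminus U$. Only finitely many members of $\mathcal T_s$ meet $K''$. By Lemma \ref{lem:core} with $h=\id$, we can now choose $\delta$ so that $g$ is $\epsilon/3$-small and $g(T)$ is thick for every $T\in\mathcal T_s$.

Proposition \ref{prop:main}, applied on all of $\R^3$, gives an $\epsilon$-small contactomorphism $\bar f=g\circ\phi$. The map $g$ is already contact outside $\supp g\setminus K'$, so $\phi$ is supported within distance $sL$ of this set. Therefore $\bar f=f$ near $K$, and $\bar f$ has the required support.

In general we use induction on the number of Darboux charts needed to cover $K$. Write $K=K_1\cup K_2$, where $K_2$ and a compact neighborhood $K_1'\subset U$ of $K_1$ are each covered by fewer charts. Apply the statement to $f$ and $K_1'$, with a constant $\epsilon_1$, to get $f_1$. Then $f_1^{-1}f$ is $(\delta+\epsilon_1)$-small and is the identity on $K_1'$. Apply the statement to $f_1^{-1}f$ and $K_2$, with a constant $\epsilon_2$, to get $f_2$. If $\epsilon_2$ is less than the distance from $K_1$ to $M\setminus K_1'$, then $f_2$ is the identity near $K_1$. Hence $\bar f=f_1f_2$ equals $f$ near $K$. It has the remaining properties if $\epsilon_2$, $\epsilon_1$ and $\delta$ are chosen small enough, in this order.
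\end{proof}

\subsection{Local approximation}

\begin{lem}
\label{lem:local}
Let $W\subset\R^3$ be bounded and open, and let $h$ be an orientation-preserving topological embedding of a neighborhood of $\overline W$ into $\R^3$. Assume that $h(T)$ is thick whenever $s>0$, $T\in\mathcal T_s$ and $\overline T\subset W$. Then $h$ is locally contact on $W$.
\end{lem}
\begin{proof}
Fix $s$. There are finitely many $T\in\mathcal T_s$ with $\overline T\subset W$. For each of them, choose a core $\Lambda_T$ of $h(T)$ that is a Legendrian unknot with $\tb=-1$. Use \ref{T1} to approximate $h$ by a smooth embedding $g$. If the approximation is close enough, then $g$ preserves the orientation, and Lemma \ref{lem:core}, applied to the core $h^{-1}(\Lambda_T)$ of $T$, shows that $\Lambda_T$ is a core of $g(T)$.

Proposition \ref{prop:main} now gives an $sL$-small diffeomorphism $\phi$ of $W$ such that $g\circ\phi$ is contact at distance more than $sL$ from $\R^3\setminus W$. As $s\to0$ and $g\to h$, the embeddings $g\circ\phi$ converge uniformly to $h$.
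\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

The implication (1)$\Rightarrow$(2) is clear, and (3)$\Rightarrow$(2) is Lemma \ref{lem:local}.

For (2)$\Rightarrow$(3), choose a Darboux chart $U$ around a given point so small that $h|_U$ is a uniform limit of contact embeddings $\varphi_i$ into a Darboux chart $U'\supset h(U)$. These preserve the orientation, and hence so does $h$. Let $N\subset U$ be thick, and let $\Lambda$ be a core that is a Legendrian unknot with $\tb=-1$. Then $\varphi_i(\Lambda)$ is also such an unknot. For large $i$ it is a core of $h(N)$, by Lemma \ref{lem:core}.

It remains to prove (2)$\Rightarrow$(1), and we may assume that $M$ is connected. We use the following way of patching approximations. Let $C\subset W\subset M$, where $C$ is compact and $W$ is open and relatively compact. Let $f_1$ and $f_2$ be contact embeddings that are sufficiently close to $h$ on a fixed neighborhood of $\overline W$. By a degree argument the image of $f_2$ contains $f_1(W)$, so $f_2^{-1}f_1$ is defined on $W$. It is as small as we wish. Proposition \ref{prop:cutoff} then gives an arbitrarily small contactomorphism $k$, compactly supported in $W$, such that
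\begin{equation}
\label{eq:patch}
f_2\circ k=f_1\quad\text{near }C.
\end{equation}

First we show that $h$ is a uniform limit of contact embeddings near any compact set. By (2) and induction, it is enough to treat a union $K_1\cup K_2$ of two compact sets near each of which this holds. Take small relatively compact open neighborhoods $V_i\supset K_i$ and approximations $f_i$ defined near $\overline{V_i}$. Apply \eqref{eq:patch} with $C=\overline{V_1}\cap\overline{V_2}$. Then $f_1|_{V_1}$ and $f_2k|_{V_2}$ fit together to a contact immersion close to $h$. On a fixed compact neighborhood of $K_1\cup K_2$ in $V_1\cup V_2$, two points with the same image are close to each other, because $h$ is injective. They therefore lie in a common $V_i$, and so they are equal.

Now take a proper function $\rho\colon M\to[0,\infty)$, and write $M_I=\rho^{-1}(I)$. For each integer $j\ge0$, choose a contact embedding $f_j$ of $M_{(j-1,j+2)}$ that is $\eta_j$-close to $h$. For $j\ge1$, use \eqref{eq:patch} to find $k_j$, supported in $M_{(j-1/3,j+1/3)}$, with $f_jk_j=f_{j-1}$ on $M_{[j-1/4,j+1/4]}$. Put $k_0=\id$, and define
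$$\varphi=f_j\circ k_j\quad\text{on }M_{(j-1/4,\,j+5/4)}.$$
These definitions agree on the overlaps, so $\varphi$ is a contact immersion.

Each $\eta_j$ is subject to only finitely many conditions. We can therefore arrange that $d(\varphi(x),h(x))<\epsilon(x)$ and $|\rho\circ h^{-1}\circ\varphi-\rho|<1/8$ everywhere. The second inequality shows that $\varphi$ is proper. It also shows that two points with the same image lie in a common set $M_{(j-1/4,j+5/4)}$, on which $\varphi$ is injective. A proper injective local diffeomorphism into the connected manifold $M'$ is a diffeomorphism. \qed

\subsection{Proof of Corollary \ref{cor:shape}}

We verify Condition (3) of Theorem \ref{thm:approx}. Let $U$ be a Darboux chart that $h$ maps into a Darboux chart, and let $N\subset U$ be thick. Then $N$ has a Legendrian core with $\tb=-1$ and a compact standard neighborhood
$$N_0=\left(S^1_\theta\times\{p^2+z^2\le r^2\},\ \ker(dz-p\,d\theta)\right)\subset N$$
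of this core. We measure slopes on unknotted solid tori in meridians per Seifert longitude.

For a circle $\gamma$ in the open half-disc $\{p>0,\ p^2+z^2<r^2\}$, the torus $S^1\times\gamma$ is pre-Lagrangian. While a characteristic leaf goes once around $\gamma$, the coordinate $\theta$ changes by $\oint_\gamma dz/p$. The absolute value of this integral takes all positive values as $\gamma$ varies. For each $k\ge1$ we thus get a pre-Lagrangian torus $\Sigma_k$, parallel to $\partial N_0$, whose leaves have slope $-1\pm1/k$, with a sign that is independent of $k$. The leaves of $\Sigma_1$ are unknots whose $\tb$ equals this slope. So the sign is negative by Bennequin's inequality.

By hypothesis, the image of a thin product neighborhood of $\Sigma_k$ contains a pre-Lagrangian torus $\Sigma_k'$ homotopic to $h|_{\Sigma_k}$, with leaves in the corresponding homology class. It is incompressible in this neighborhood, and hence isotopic to $h(\Sigma_k)$. If $h$ reversed the orientation on $U$, the leaves of $\Sigma_1'$ would be unknots with $\tb=2$. So $h$ preserves the orientation, and $\Sigma_k'$ has slope $-1-1/k$.

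Choose a smooth compact solid torus $V\subset h(N)$ with convex boundary, which is concentric with $h(N_0)$ and contains it in its interior. Let $\sigma$ be the slope of its dividing curves. Since $V$ is tight, the slopes of the boundary-parallel convex tori in $V$ are exactly the rational numbers in $(-\infty,\sigma]$; see \cite{Gi00} and \cite[Section 4]{Ho}. Each $\Sigma_k'$ can be perturbed to a convex torus of the same slope, so $\sigma\ge-1$. Hence $V$ contains a boundary-parallel convex torus of slope $-1$. A Legendrian realization of a curve parallel to its dividing curves is an unknotted core of $h(N)$ with $\tb=-1$. \qed

\subsection{Proof of Corollary \ref{cor:lipschitz}}

We claim that there is $\kappa_0>1$ such that, for every $s>0$ and $T\in\mathcal T_s$, every $\kappa_0$-bi-Lipschitz embedding $(T,d_c)\to(\R^3,d_c)$ preserves the orientation and has thick image. Using dilations and the action of $G$, it suffices to treat one fixed $T$.

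If the claim fails, there are counterexamples $h_i$ whose bi-Lipschitz constants tend to $1$. After composing with Heisenberg translations and passing to a subsequence, they converge uniformly to an isometric embedding $h_\infty$ of $T$. An isometry between open subsets of the Heisenberg group is the restriction of a translation composed with a graded automorphism \cite{LO}, and hence of a contactomorphism of $\R^3$. So $h_\infty$ preserves the orientation and $h_\infty(T)$ is thick. By Lemma \ref{lem:core} the same holds for $h_i$ when $i$ is large. This contradiction proves the claim.

Now take $1<\kappa<\kappa_0$. Around any point we can choose Darboux coordinates in which the given inner product on the contact plane at that point is the standard one. On small neighborhoods of the point, the ratio of the given metric to $d_c$ is then arbitrarily close to $1$. In such coordinates, a $\kappa$-bi-Lipschitz homeomorphism is locally $\kappa_0$-bi-Lipschitz for $d_c$. It is locally contact by Lemma \ref{lem:local}, and Theorem \ref{thm:approx} applies. \qed

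\section{Smoothing $C^0$-contact manifolds (Proof of Theorem \ref{thm:smoothing})}

Uniqueness is Theorem \ref{thm:approx}, applied to the identity map between two smoothings. For existence we need the following lemma, in which distances are Euclidean.

\begin{lem}
\label{lem:extend}
Let $O\subset(\R^3,\xi_{st})$ be bounded and open. There is a continuous function $\epsilon\colon O\to(0,\infty)$ such that every locally contact homeomorphism $g\colon O\to O$ with $|g(x)-x|<\epsilon(x)$ extends by the identity to a locally contact homeomorphism $\hat g$ of $\R^3$.
\end{lem}
\begin{proof}
Let $r(x)$ be the distance from $x$ to $\R^3\setminus O$. For $j\ge1$ put
$$Z_j=\{r=1/j\}\subset U_j=\left\{\tfrac{1}{j+1/3}<r<\tfrac{1}{j-1/3}\right\}.$$
Let $\delta_j$ be given by Proposition \ref{prop:cutoff} for $Z_j\subset U_j$ and the constant $1/j$. The sets $U_j$ form a locally finite family in $O$. So we can choose $\epsilon\le\min(r,1)$ with $\epsilon<\delta_j/2$ on $U_j$ for every $j$.

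Given $g$, Theorem \ref{thm:approx} provides contactomorphisms $g_j$ of $O$ with $|g_j(x)-g(x)|<\epsilon(x)/j$. Then $g_j$ is $\delta_j$-small on $U_j$. Hence it agrees near $Z_j$ with a $1/j$-small contactomorphism $k_j$ supported in $U_j$. Define $\hat g_j$ to be $k_j^{-1}g_j$ on $\{r\ge1/j\}$ and the identity elsewhere.

The map $\hat g_j\colon\R^3\to\R^3$ is a contact immersion that is the identity outside a compact set. It is therefore a covering map, and so a contactomorphism. By construction $|\hat g_j-\hat g|\le2/j$ everywhere. Thus the bijection $\hat g$ is continuous, hence a homeomorphism, and it is a uniform limit of contactomorphisms.
\end{proof}

Let $X$ be a $C^0$-contact 3-manifold. Cover it by countably many charts $V_1,V_2,\ldots$ with bounded images in $\R^3$. Assume that $X_i=V_1\cup\dots\cup V_i$ has a smoothing $\sigma$. It is enough to extend $\sigma$ to $X_{i+1}$ without changing it on $X_i$.

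Identify $V_{i+1}$ with its image in $\R^3$, and put $O=X_i\cap V_{i+1}$. The identity map $(O,\sigma)\to(O,\xi_{st})$ is locally contact. By Theorem \ref{thm:approx} there is a contactomorphism $g\colon(O,\sigma)\to(O,\xi_{st})$ with $|g(x)-x|<\epsilon(x)$, where $\epsilon$ is the function from Lemma \ref{lem:extend}. As a map from $(O,\xi_{st})$ to itself, $g$ is locally contact. So $\hat g$ restricts to a locally contact homeomorphism of $V_{i+1}$.

Pull back the standard smooth and contact structures on $V_{i+1}$ by $\hat g$. The result is a smoothing of $V_{i+1}$ that equals $\sigma$ on $O$. Together with $\sigma$, it defines a smoothing of $X_{i+1}$. \qed

\section{Families of small contactomorphisms (Proof of Theorem \ref{thm:homotopy})}

We need one further input. By Eliashberg--Mishachev \cite{EM} and Hatcher \cite{Hat}, the group of compactly supported contactomorphisms of $(\R^3,\xi_{st})$ is contractible. Thus a sphere of contactomorphisms with a common compact support bounds a disc of contactomorphisms with a common compact support.

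Let $M$ be closed. A {\bf family} $f=(f_z)_{z\in Z}$ is parametrized by a finite simplicial complex $Z$ and is continuous in the $C^\infty$-topology. Its support is the closure of the union of the supports of its members. Consider the following two statements.

\begin{enumerate}
\item[$(E_k)$] Proposition \ref{prop:cutoff} holds for families $f$ and $\bar f$ over any $Z$ with $\dim Z\le k$, with $\delta$ independent of $Z$.
\item[$(L_k)$] For every $\epsilon>0$ there is $\delta>0$ such that each $\delta$-small family $f$ of contactomorphisms over $S^k$ extends to an $\epsilon$-small family over $D^{k+1}$ with support in $B_\epsilon(\supp f)$.
\end{enumerate}

The statement $(E_0)$ is Proposition \ref{prop:cutoff}. The next two lemmas therefore prove $(L_k)$ for all $k$ by induction, which gives Part (1) of the theorem.

\begin{lem}
$(E_k)$ implies $(L_k)$.
\end{lem}
\begin{proof}
Thicken the handles of a fine triangulation. This gives a cover of $M$ by four open sets $W_0,\ldots,W_3$, each of which is a finite disjoint union of tight open balls of diameter less than $\epsilon/4$. By \ref{C4} these balls are Darboux charts. Choose compact sets $K_i\subset W_i$ that cover $M$, and $\eta<\epsilon/8$ such that $\overline{B_{4\eta}(K_i)}\subset W_i$.

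Put $f^0=f$. Given $f^i$, apply $(E_k)$ to $\overline{B_{4\eta}(K_i)}\subset W_i$, with a constant $\epsilon_i<\eta$. This gives a family $g^i$ supported in $W_i$, and we put $f^{i+1}=(g^i)^{-1}f^i$. All four steps are possible if $\epsilon_3,\ldots,\epsilon_0,\delta$ are chosen small enough, in this order.

The family $f^{i+1}$ is the identity on $B_{4\eta}(K_i)$, and its support lies in $B_\eta(\supp f^i)$. Hence $f^4$ is the identity on every $K_i$. It follows that
$$f=g^0g^1g^2g^3,\qquad\supp g^i\subset W_i\cap B_{4\eta}(\supp f).$$
In each ball of $W_i$ on which $g^i$ is non-trivial, extend $g^i$ over $D^{k+1}$ with compact support in that ball. The extended family is $\epsilon/4$-small and is supported in $B_\epsilon(\supp f)$. The composition of the four extensions is the required family.
\end{proof}

\begin{lem}
The statements $(L_j)$ for $j<k$ imply $(E_k)$.
\end{lem}
\begin{proof}
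Let $K\subset U$ and $\epsilon$ be given. Choose $\eta<\epsilon/(k+2)$ and an open set $U'$ such that
$$K'=\overline{B_{(k+1)\eta}(K)}\subset U'\qquad\text{and}\qquad B_{(k+1)\eta}(U')\subset U.$$
Let $K''\subset U'$ be a compact neighborhood of $K'$. We will use constants $\epsilon_0<\dots<\epsilon_k<\eta$.

We first solve the problem locally in $Z$. For $w\in Z$, Proposition \ref{prop:cutoff} gives an $\epsilon_0$-small contactomorphism $b$ that equals $f_w$ near $K''$ and is supported in the open set $A=U'\cap B_\eta(\supp f)$. For $z$ close to $w$, the embedding $b^{-1}f_z$ is $C^\infty$-close to the inclusion near $K''$. Its graph is thus the one-jet of a small function in Lychagin's chart; see \cite[Chapter 6]{Ba}. (If $\xi$ is not co-orientable, use sections of $TM/\xi$ instead of functions.) Multiply this function by a fixed cut-off function that is supported in $\Int K''$ and equals $1$ near $K'$. We obtain contactomorphisms $c_z$ that equal $b^{-1}f_z$ near $K'$ and are supported in $K''\cap\supp(b^{-1}f_z)$. For $z$ near $w$, the family $b\circ c_z$ is $\epsilon_0$-small, equals $f_z$ near $K'$, and is supported in $A$.

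Subdivide $Z$ so that each closed simplex $\sigma$ carries such a family $s^\sigma$. By induction on $j\le k$, we construct an $\epsilon_j$-small family $\bar f$ over the $j$-skeleton which equals $f$ on $B_{(k+1-j)\eta}(K)$ and is supported within distance $j\eta$ of $A$. At the vertices we use the families $s^\sigma$.

Let $\sigma$ be a $(j+1)$-simplex. Over $\partial\sigma$, the family $(s^\sigma)^{-1}\bar f$ is $2\epsilon_j$-small. It is the identity on $B_{(k+1-j)\eta}(K)$ and is supported within distance $j\eta$ of $A$. Extend it over $\sigma$ by $(L_j)$, with the constant $\epsilon_{j+1}/2$. This enlarges the support by less than $\eta$. Composing with $s^\sigma$ extends $\bar f$ over $\sigma$ as required. All steps are possible if $\epsilon_k,\ldots,\epsilon_0,\delta$ are chosen small enough, in this order, and these choices do not depend on $Z$.
\end{proof}

We finally prove Part (2) of the theorem. The $C^0$-distance is invariant under composition on the right. So Part (1) and induction over skeleta give the following statement for each $n$.

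\begin{enumerate}
\item[$(*)$] For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $Z$ be a finite complex of dimension at most $n+1$, and let $Z_0$ be a subcomplex that contains all the vertices. Consider a family of contactomorphisms over $Z_0$ that has $C^0$-diameter less than $\delta$ on $\sigma\cap Z_0$ for each simplex $\sigma$ of $Z$. Then it extends to a family over $Z$ that has $C^0$-diameter less than $\epsilon$ on each simplex.
\end{enumerate}

Let $F\colon D^n\to\overline{\Cont}(M,\xi)$ be a continuous map whose restriction to $S^{n-1}$ is a continuous map to $\Cont(M,\xi)$. We must show that $F$ is homotopic, relative to $S^{n-1}$, to a continuous map to $\Cont(M,\xi)$.

Triangulate $D^n$ more and more finely, approximate $F$ by contactomorphisms at the interior vertices, and apply $(*)$. This gives families $F_i\colon D^n\to\Cont(M,\xi)$ that equal $F$ on $S^{n-1}$ and converge uniformly to $F$ in the $C^0$-distance.

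Next apply $(*)$ to $Z=D^n\times[0,1]$, with $Z_0$ its boundary. Here we triangulate $D^n$ finely and subdivide the prisms without adding vertices. For large $i$ we obtain homotopies from $F_i$ to $F_{i+1}$, relative to $S^{n-1}$, whose tracks have $C^0$-diameters tending uniformly to zero. Their concatenation extends continuously to a homotopy in $\overline{\Cont}(M,\xi)$ from some $F_{i_0}$ to $F$, relative to $S^{n-1}$. \qed

\end{document}
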